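\documentclass[a4paper,oneside,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\calA}{\mathcal A}
\newcommand{\calB}{\mathcal B}
\newcommand{\calJ}{\mathcal J}
\newcommand{\calV}{\mathcal V}
\newcommand{\calZ}{\mathcal Z}
\newcommand{\rmH}{\mathrm H}
\newcommand{\KM}{\mathrm K^{\mathrm M}}
\newcommand{\defeq}{\vcentcolon=}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
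\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator*{\hocolim}{hocolim}

\begin{document}

\title{An unstable fundamental theorem for the homology of linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20G10, 19D55, 19D45, 20E42}
\keywords{Homology of linear groups, Laurent polynomials, rigidity, homological stability}

\begin{abstract}
Let $k$ be an infinite field. We show that, in every rank and every degree, the integral
homology of $\GL_n(k[t,t^{-1}])$ is the weight $n$ part of the Hochschild homology of the
groupoid of $k$-vector spaces. We prove the rigidity conjecture for the homology of
reductive groups in the case of the punctured affine line. We also find the optimal
stability range for $\GL_n(k[t,t^{-1}])$ and compute the first obstruction to stability.
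\end{abstract}

\maketitle

\section{Introduction}

Two of Quillen's basic results on the $\mathrm K$-theory of a field $k$ are homotopy
invariance and the fundamental theorem \cite{Qui}:
\[
\mathrm K_d(k[t])\cong \mathrm K_d(k),\qquad
\mathrm K_d(k[t,t^{-1}])\cong \mathrm K_d(k)\oplus \mathrm K_{d-1}(k).
\]
Both concern the infinite general linear group, and one may ask what remains of them for a
group of fixed rank. The first survives unchanged. By work of Soul\'e \cite{Sou} and Knudson
\cite{Knu97}, the inclusion $\SL_n(k)\subseteq\SL_n(k[t])$ is a homology isomorphism when $k$
is infinite. The second has been harder to formulate. What is known about groups over
$k[t,t^{-1}]$ includes
\begin{itemize}
\item computations for $\SL_2$, due to Knudson \cite{Knu96} and Hutchinson \cite{Hut};
\item a spectral sequence for $\SL_n$, for which Knudson found the first page and enough
differentials to obtain $\rmH_2$ \cite{Knu97}; and
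\item van der Kallen's stability theorem \cite{vdK}, which reduces the homology of $\GL_n$ to
$\mathrm K$-theory in degrees up to about $n/2$.
\end{itemize}

One reason to study such groups is the Friedlander--Milnor conjecture on the homology of
$G(k)$ with finite coefficients, where $G$ is reductive and $k$ is algebraically closed. It
would follow from the \emph{rigidity conjecture}, which predicts that for a smooth connected
affine curve $C$ over $k$ and a prime $\ell\ne\operatorname{char}k$, the specialization map
\[
\ev_x\colon\rmH_*(G(k[C]),\Z/\ell)\to\rmH_*(G(k),\Z/\ell)
\]
does not depend on the point $x\in C(k)$; see \cite{Knu99} and \cite[Chapter 5]{Knu01}.
Suslin proved the corresponding statement in $\mathrm K$-theory using transfers \cite{Sus83}.
Transfers raise the rank, so they say nothing outside the stable range.

In this note we give the unstable form of the fundamental theorem, and we prove the rigidity
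conjecture for $C=\Gm$. Let $\calV$ be the groupoid of finite-dimensional $k$-vector spaces,
with the monoidal structure given by direct sum. Its cyclic bar construction is a disjoint
union of pieces $\calZ^n$ indexed by total dimension. We show in Theorem~\ref{thm:fund} that
\begin{equation}\label{eq:intro1}
\rmH_*(\GL_n(k[t,t^{-1}]),\Z)\cong\rmH_*(\calZ^n,\Z)\qquad\text{for all }n.
\end{equation}
Theorem~\ref{thm:rig} establishes rigidity on $\Gm$ for every reductive group and in every
degree. Finally, we deduce from \eqref{eq:intro1} that
\begin{equation}\label{eq:intro2}
\rmH_d\bigl(\GL_n(k[t,t^{-1}]),\GL_{n-1}(k[t,t^{-1}]);\Z\bigr)\cong
\begin{cases}0,&d<n,\\ \KM_n(k)\oplus\KM_{n-1}(k),&d=n.\end{cases}
\end{equation}

We do not prove the rigidity conjecture for arbitrary curves, nor the Friedlander--Milnor
conjecture. Our arguments depend on the fact that bundles on $\mathbb P^1$ with parabolic
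structure at two points have no moduli, and this fails for a general curve.

\subsection{Outline}
Section~\ref{sec:loop} recalls the two buildings attached to a split reductive group over
$k[t,t^{-1}]$. In Section~\ref{sec:parahoric} we show that a parahoric subgroup has the same
homology as its Levi factor. This gives a model for the homology of the whole group that is
built from reductive groups over $k$.

In Section~\ref{sec:fund} we identify such a model for $\GL_n$ with a cyclic bar
construction. Section~\ref{sec:rig} contains the proof of rigidity. Two specialization maps
are conjugate on each Levi factor, and the conjugating elements fail to be compatible only by
elements of uniquely divisible groups, which homology with finite coefficients does not see.
Section~\ref{sec:stab} is devoted to \eqref{eq:intro2}.

Appendix~\ref{app} collects the homological tools used in the text.

\subsection{Relationship to other works}
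For $\SL_n$, Theorem~\ref{thm:parahoric} is due to Knudson, who used it to find the first page
of his spectral sequence \cite{Knu97}. Our proof for general $G$ follows the method of Soul\'e
and Knudson, and we make no claim of novelty for that method. The description of a
classifying space as a homotopy colimit over Levi factors is familiar for topological
Kac--Moody groups \cite{BK}. Foley obtained it for discrete Kac--Moody groups in
characteristic $p$, with coefficients prime to $p$ \cite{Fol}. Lemma~\ref{lem:center} is a
version of the ``center kills'' argument of Nesterenko and Suslin \cite{NS}. The relation
between the bar construction of $\calV$ and the Steinberg module, which we use in
Lemma~\ref{lem:bar}, is found in the work of Galatius, Kupers and Randal-Williams \cite{GKRW}.

To our knowledge, Theorems~\ref{thm:fund}, \ref{thm:rig} and \ref{thm:stab} are new in this
generality. Earlier work in all degrees on curves other than the affine line has concentrated
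on groups of small rank; see \cite{Knu99,Wen18,Wen16}.

\subsection{Conventions and notation}
Throughout, $k$ is an infinite field and $R\defeq k[t,t^{-1}]$. For $a\in k^\times$ we write
$\ev_a$ for any map induced by the homomorphism $R\to k$, $t\mapsto a$. All groups are
discrete, and homology has integral coefficients unless others are named. A \emph{homology
equivalence} is a map that induces an isomorphism on integral homology. We identify groupoids
with their nerves and simplicial spaces with their realizations. If a group $H$ acts on a space
$X$, then $X_{\mathrm hH}$ is the space of homotopy orbits.

\section{Loop groups and their buildings}\label{sec:loop}

Let $G$ be a split connected reductive group over $k$, with split maximal torus $T$,
cocharacter lattice $X_*$, root system $\Phi$ and coroot lattice $Q^\vee$. Fix
parametrizations $u_\alpha$ of the root subgroups, and put $\calA\defeq Q^\vee\otimes\mathbb R$.

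An \emph{affine root} is a function $\beta=\alpha+m$ on $\calA$, with $\alpha\in\Phi$ and
$m\in\Z$. Its root subgroup is
\[
U_\beta\defeq\{u_\alpha(ct^m):c\in k\}\subseteq G(R).
\]
The zero loci of the affine roots divide $\calA$ into cells, each of which contains a rational
point. For $x\in\calA$, let $W_x$ be the finite group generated by the reflections in the zero
loci that pass through $x$.

\begin{definition}\label{def:groups}
Let $\Gamma\subseteq G(R)$ be the subgroup generated by $T(k)$ and all the $U_\beta$. For
$x,y\in\calA$ we put
\begin{align*}
P_x^+&\defeq\langle T(k),\,U_\beta:\beta(x)\ge0\rangle,\\
P_y^-&\defeq\langle T(k),\,U_\beta:\beta(y)\le0\rangle,\\
L_{x,y}&\defeq\langle T(k),\,U_\beta:\beta(x)=\beta(y)=0\rangle,\\
U_{x,y}&\defeq\langle U_\beta:\beta(x)\ge0\ge\beta(y),\ \beta(x)>\beta(y)\rangle,
\end{align*}
and $L_x\defeq L_{x,x}$. These groups depend only on the open cells containing $x$ and $y$.
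\end{definition}

If $G$ is semisimple and simply connected, then $\Gamma=G(R)$ because $R$ is Euclidean
\cite[\S8]{Ste}. If $G=\GL_n$, then $\Gamma$ consists of the matrices whose determinant lies
in $k^\times$. We will use the following standard facts.

\begin{prop}\label{prop:twin}
The group $\Gamma$ acts on two contractible polysimplicial complexes $\calB^+$ and $\calB^-$,
each containing $\calA$ as a subcomplex. An element that preserves a cell fixes it pointwise,
and the following hold:
\begin{enumerate}
\item The stabilizer of $x\in\calA\subseteq\calB^\pm$ is $P_x^\pm$. A closed alcove of $\calA$
meets every $\Gamma$-orbit in $\calB^+$ exactly once.
\item For $x\in\calA$, every $P_x^+$-orbit in $\calB^-$ meets $\calA$ in exactly one
$W_x$-orbit.
\item For $x,y\in\calA$ we have $P_x^+\cap P_y^-=L_{x,y}\ltimes U_{x,y}$.
\end{enumerate}
\end{prop}

\begin{proof}
The complexes are the Bruhat--Tits buildings at $t=0$ and $t=\infty$. For $G$ simply connected
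and almost simple they form the twin building of $G(R)$. Part (2) is then the Birkhoff
decomposition, and (3) is the Levi decomposition of the fixator of two facets of opposite
signs; see \cite[Chapter I]{Abr}, \cite[Chapter 8]{AB} and \cite[Chapitre 6]{Rem}. In general
we take the product of the buildings of the almost simple factors of the simply connected
cover $G^{\mathrm{sc}}$ of the derived group. The group $\Gamma$ is the product of $T(k)$ and
the image of $G^{\mathrm{sc}}(R)$, and $T(k)$ fixes $\calA$ pointwise in both buildings. The
statements therefore follow from the first case.
\end{proof}

\section{Homotopy invariance for parahoric subgroups}\label{sec:parahoric}

The results of the later sections all rest on the following theorem.

\begin{theorem}\label{thm:parahoric}
For every $x\in\calA$, the map $BL_x\to BP_x^+$ is a homology equivalence.
\end{theorem}

We first treat the stabilizers for the action of $P_x^+$ on $\calB^-$.

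\begin{lemma}\label{lem:stab}
For all $x,y\in\calA$, the map $BL_{x,y}\to B(P_x^+\cap P_y^-)$ is a homology equivalence.
\end{lemma}

\begin{proof}
We may assume that $x$ and $y$ are rational. Choose $N>0$ such that $\lambda\defeq N(x-y)$ lies
in $Q^\vee$. The cocharacter $\lambda$ acts on $U_\beta$ with weight $N(\beta(x)-\beta(y))$.
Hence $\lambda(k^\times)$ is central in $L_{x,y}$, and it acts with positive weight on each of
the finitely many root subgroups that generate $U_{x,y}$.

Let $U^{\ge w}$ be the subgroup generated by those of weight at least $w$. The set of affine
roots defining $U_{x,y}$ contains every affine root that is a positive combination of its
members, and no two of its members have opposite linear parts. By the Chevalley commutator
formula, the $U^{\ge w}$ form a finite central series of $U_{x,y}$. The quotient
$U^{\ge w}/U^{\ge w+1}$ is the direct sum of the root subgroups of weight $w$. We conclude by
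Proposition~\ref{prop:twin}(3) and Lemma~\ref{lem:center}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:parahoric}]
Let $D\subseteq\calA$ be a closed chamber for the reflection group $W_x$. It is a convex
subcomplex containing $x$, and by Proposition~\ref{prop:twin}(2) it meets each $P_x^+$-orbit in
$\calB^-$ exactly once. Consider the $L_x$-complex
\[
\mathcal Y\defeq(L_x\times D)/\!\sim,\qquad (g,y)\sim(g',y)\iff g^{-1}g'\in L_{x,y}.
\]
An affine root that vanishes at $x$ and at $y$ vanishes on the segment between them. Thus
$(g,y)\mapsto(g,x+s(y-x))$, for $0\le s\le1$, is a well-defined homotopy on $\mathcal Y$. It is
constant for $s=0$, because $L_{x,x}=L_x$. So $\mathcal Y$ is contractible.

The map $\mathcal Y\to\calB^-$ given by $(g,y)\mapsto gy$ is equivariant for the inclusion
$L_x\subseteq P_x^+$, and it is bijective on orbits of cells. On stabilizers it induces the maps
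of Lemma~\ref{lem:stab}. Lemma~\ref{lem:compare} now shows that
\[
BL_x\simeq\mathcal Y_{\mathrm hL_x}\to(\calB^-)_{\mathrm hP_x^+}\simeq BP_x^+
\]
is a homology equivalence.
\end{proof}

Let $\calJ$ be the set of nonempty faces of a fixed closed alcove, ordered by letting
$F\le F'$ when $F'\subseteq F$. For $F\in\calJ$ put $L_F\defeq L_x$ and $P_F\defeq P_x^+$, where
$x$ is an interior point of $F$. Both are covariant functors on $\calJ$.

\begin{corollary}\label{cor:hocolim}
The inclusions $L_F\subseteq\Gamma$ induce a homology equivalence
$\hocolim_{F\in\calJ}BL_F\to B\Gamma$.
\end{corollary}

\begin{proof}
By Proposition~\ref{prop:twin}(1) we have
$\hocolim_F BP_F\simeq(\calB^+)_{\mathrm h\Gamma}\simeq B\Gamma$. Apply
Theorem~\ref{thm:parahoric} to each $F$.
\end{proof}

\section{The fundamental theorem}\label{sec:fund}

\begin{definition}
Let $\calZ^n_p$ be the groupoid of tuples $(V;V_0,\dots,V_p)$, where $V$ is a $k$-vector space
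of dimension $n$ and the $V_i$ are subspaces, possibly zero, with $V=V_0\oplus\dots\oplus V_p$.
These form a simplicial groupoid $\calZ^n$. The face $d_i$ adds $V_i$ and $V_{i+1}$ if $i<p$,
the face $d_p$ adds $V_p$ to $V_0$, and the degeneracies insert a zero summand.
\end{definition}

Forgetting $V$ gives an equivalence $\coprod_n\calZ^n_p\simeq\calV^{p+1}$, under which the faces
become direct sums of cyclically adjacent terms. In other words, $\coprod_n\calZ^n$ is the
cyclic bar construction of $(\calV,\oplus)$. Adding a summand to $V_0$ defines maps
\begin{equation}\label{eq:sum}
B\GL_m(k)\times\calZ^n\to\calZ^{m+n}.
\end{equation}

\begin{theorem}\label{thm:fund}
For every $n\ge0$ there is a zigzag of homology equivalences between $\calZ^n$ and
$B\GL_n(R)$. Under these zigzags, the maps \eqref{eq:sum} correspond to the block sums
$\GL_m(k)\times\GL_n(R)\to\GL_{m+n}(R)$.
\end{theorem}

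For the proof we compare lattices in $k(t)^n$ with gradings of $R^n$.

\begin{construction}\label{constr:XY}
Put $\mathcal O\defeq k[t]_{(t)}$. Let $X$ be the simplicial set whose $p$-simplices are the
chains of $\mathcal O$-lattices in $k(t)^n$ of the form
\[
\Lambda_0\supseteq\Lambda_1\supseteq\dots\supseteq\Lambda_p\supseteq t\Lambda_0.
\]
The faces and degeneracies omit and repeat one of $\Lambda_0,\dots,\Lambda_p$.

Let $Y_p$ be the set of decompositions $R^n=\bigoplus_{j\in\Z}V_j$ into $k$-subspaces such that
$tV_j=V_{j+p+1}$ for all $j$. Such a decomposition has $p+1$ \emph{cuts}
\[
(A_i,B_i)\defeq\Bigl(\bigoplus_{j>i}V_j,\ \bigoplus_{j\le i}V_j\Bigr),\qquad0\le i\le p.
\]
The cuts determine it, since $V_i=A_{i-1}\cap B_i$ for $1\le i\le p$ and
$V_0=t^{-1}A_p\cap B_0$. Omitting the $i$th cut amounts to merging $t^mV_i$ with $t^mV_{i+1}$
for every $m$, and repeating a cut inserts zero summands. In this way $Y$ becomes a simplicial
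set. The group $\GL_n(R)$ acts on $X$ and on $Y$, and $\Lambda_i\defeq\mathcal OA_i$ defines an
equivariant simplicial map $Y\to X$.
\end{construction}

\begin{lemma}\label{lem:Xcontr}
The simplicial set $X$ is contractible.
\end{lemma}

\begin{proof}
For $j\in\Z$, the rule $f_j(\Lambda)\defeq\Lambda+t^j\mathcal O^n$ defines a simplicial map
$X\to X$. For a $p$-simplex as above and $0\le i\le p$, the chain
\[
f_{j-1}\Lambda_0\supseteq\dots\supseteq f_{j-1}\Lambda_i\supseteq f_j\Lambda_i
\supseteq\dots\supseteq f_j\Lambda_p
\]
is a $(p+1)$-simplex, because
$f_j\Lambda_p\supseteq t\Lambda_0+t^j\mathcal O^n=tf_{j-1}\Lambda_0$. These simplices form a
homotopy from $f_{j-1}$ to $f_j$. On a given finite subcomplex, $f_j$ is the inclusion for
$j\gg0$ and is constant for $j\ll0$.
\end{proof}

\begin{lemma}\label{lem:YtoB}
The projection $Y_{\mathrm h\GL_n(R)}\to B\GL_n(R)$ is a homology equivalence.
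\end{lemma}

\begin{proof}
By Lemmas~\ref{lem:Xcontr} and \ref{lem:compare}, it is enough to check that each map
$Y_p\to X_p$ is bijective on orbits and induces homology isomorphisms on stabilizers.

Given an element of $Y_p$, the union of $k$-bases of $V_1,\dots,V_{p+1}$ is an $R$-basis
$e_1,\dots,e_n$ of $R^n$. So the orbits on $Y_p$ are classified by the dimensions of
$V_1,\dots,V_{p+1}$. For any lattice $\Lambda$, the intersection $\Lambda\cap R^n$ is a free
$k[t]$-module, and a basis of it is a basis both of $\Lambda$ and of $R^n$. Hence $\GL_n(R)$ is
transitive on lattices. The stabilizer $\GL_n(k[t])$ of $\mathcal O^n$ is transitive on flags of
a given type in $\mathcal O^n/t\mathcal O^n$. So the orbits on $X_p$ are classified by the
dimensions of the successive quotients, and these are the same numbers as before.

In the basis $e_1,\dots,e_n$, the stabilizer of the decomposition is the group of constant block
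diagonal matrices. The stabilizer of its image in $X_p$ is the group of $g\in\GL_n(k[t])$ such
that $g(0)$ preserves the associated flag. These are the groups $L_x$ and $P_x^+$ for
$G=\GL_n$, where $x$ is the projection to $\calA$ of the point whose $r$th coordinate is
$j/(p+1)$ when $e_r\in V_j$. Theorem~\ref{thm:parahoric} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fund}]
Send an element of $Y_p$ to the space $V\defeq R^n/(t-1)R^n$, decomposed by the images of
$V_0,\dots,V_p$. This gives a functor from the action groupoid of $\GL_n(R)$ on $Y_p$ to
$\calZ^n_p$, and these functors commute with faces and degeneracies. On both sides the
isomorphism classes are indexed by $(\dim V_0,\dots,\dim V_p)$, and the automorphism groups are
$\prod_i\GL(V_i)$. Each functor is therefore an equivalence. Together with
Lemma~\ref{lem:YtoB} we obtain homology equivalences
\[
\calZ^n\longleftarrow Y_{\mathrm h\GL_n(R)}\longrightarrow B\GL_n(R).
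\]
Adding $tk[t]^m$ to every $A_i$ and $k[t^{-1}]^m$ to every $B_i$ is a simplicial map from the
set $Y$ of rank $n$ to that of rank $m+n$. It is equivariant for the block sum and reduces to
\eqref{eq:sum} modulo $t-1$. This gives the last assertion.
\end{proof}

\begin{corollary}
Let $\F$ be a field, and let $A\defeq\bigoplus_{n,q}\rmH_q(\GL_n(k),\F)$ be the bigraded algebra
whose product is induced by block sum. There is a spectral sequence
\[
E^2_{p,q}=\HH_p(A)_{n,q}\Longrightarrow\rmH_{p+q}(\GL_n(k[t,t^{-1}]),\F).
\]
\end{corollary}

\begin{proof}
Take the spectral sequence of the simplicial space $\calZ^n$. By the K\"unneth formula, its
first page is the weight $n$ part of the Hochschild complex of $A$.
\end{proof}

\section{Rigidity on the punctured affine line}\label{sec:rig}

In this section $G$ is again any split connected reductive group. Call $a\in k^\times$
\emph{divisible} if there is a homomorphism $\Q\to k^\times$, written $r\mapsto a^r$, with
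$a^1=a$. If $k$ is algebraically closed then every $a$ is divisible, since $k^\times$ is an
injective abelian group.

\begin{theorem}\label{thm:rig}
Let $a\in k^\times$ be divisible. Then
\[
\ev_a=\ev_1\colon\rmH_*(G(k[t,t^{-1}]),\Z/m)\to\rmH_*(G(k),\Z/m)
\]
for every $m\ge1$. On integral homology, the image of $\ev_a-\ev_1$ is contained in a divisible
subgroup of $\rmH_*(G(k),\Z)$. In particular, the rigidity conjecture holds for the curve $\Gm$.
\end{theorem}

We start by reducing to a group that is covered by Corollary~\ref{cor:hocolim}. Let
$M\subseteq X_*$ be the lattice of central cocharacters, and write $t^\mu\defeq\mu(t)\in T(R)$
for $\mu\in X_*$.

\begin{lemma}\label{lem:reduce}
The subgroups $\Gamma$ and $t^M$ of $G(R)$ form a direct product. For some $N\ge1$, the
substitution $t\mapsto t^N$ maps $G(R)$ into $\Gamma\times t^M$.
\end{lemma}

\begin{proof}
The subgroup $t^M$ is central. Every character of $G$ maps $\Gamma$ into $k^\times$, and every
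nonzero $\mu\in M$ pairs nontrivially with some character of $G$. Hence $\Gamma\cap t^M=1$.

The multiplication $G^{\mathrm{sc}}\times T\to G$ is a torsor under a split torus. It is
surjective on $R$-points because $\operatorname{Pic}R=0$. As $G^{\mathrm{sc}}(R)$ is generated by
root subgroups, it follows that $G(R)=\Gamma\cdot t^{X_*}$ and that $t^{Q^\vee}\subseteq\Gamma$.
The substitution $t\mapsto t^N$ preserves $\Gamma$, so any $N$ with
$NX_*\subseteq Q^\vee\oplus M$ will do.
\end{proof}

Fix a homomorphism $r\mapsto a^r$. It induces a homomorphism $X_*\otimes\Q\to T(k)$, which we
write as $v\mapsto a^v$. For $F\in\calJ$, let $\calA_F$ be the set of rational points of the
affine span of $F$, and let $V_F$ be the $\Q$-vector space of differences of points of
$\calA_F$.

\begin{lemma}\label{lem:conj}
For $g\in L_F$ and $x\in\calA_F$ we have $\ev_1(g)=a^x\ev_a(g)a^{-x}$. Moreover, $a^v$
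centralizes $\ev_1(L_F)$ for every $v\in V_F$.
\end{lemma}

\begin{proof}
It suffices to consider generators of $L_F$, and the case $g\in T(k)$ is clear. Let
$g=u_\alpha(ct^m)$, where $\alpha+m$ vanishes on $F$. Then $\alpha(x)=-m$ and $\alpha(v)=0$.
Both claims follow from the identity $a^wu_\alpha(c')a^{-w}=u_\alpha(a^{\alpha(w)}c')$.
\end{proof}

The elements $a^x$ cannot be chosen compatibly for all faces, since the $\calA_F$ have no common
point when $\Phi\ne\varnothing$. The next construction lets us use all of them at once.

\begin{construction}\label{constr:bar}
Let $W$ be a contravariant functor from $\calJ$ to simplicial sets. We write $\mathcal X(W)$ for
the two-sided bar construction
\[
[p]\longmapsto\coprod_{F_0\le\dots\le F_p}BL_{F_0}\times W(F_p).
\]
Thus $\mathcal X(*)=\hocolim_F BL_F$. If $W\to W'$ is objectwise a homology isomorphism with
given coefficients, then so is $\mathcal X(W)\to\mathcal X(W')$.

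We use two such functors. The first is $F\mapsto BV_F$, which we denote by $BV$. The second,
denoted by $E$, takes $F$ to the groupoid with object set $\calA_F$ and exactly one arrow
between any two objects. Each $E(F)$ is contractible. There are two natural transformations
$\delta_0,\delta_1\colon E\to BV$, given on arrows by
\[
\delta_0(x\to y)\defeq0,\qquad\delta_1(x\to y)\defeq y-x.
\]
\end{construction}

\begin{proof}[Proof of Theorem~\ref{thm:rig}]
The map $\ev_a$ is the composite of $t\mapsto t^N$ and $\ev_{a^{1/N}}$, and $a^{1/N}$ is again
divisible. By Lemma~\ref{lem:reduce} it therefore suffices to prove the theorem with $G(R)$
replaced by $\Gamma\times t^M$. By Corollary~\ref{cor:hocolim}, the composite
\[
\pi\colon\mathcal X(E)\times BM\to\mathcal X(*)\times BM\to B(\Gamma\times t^M)
\]
is a homology equivalence.

Put $\mathcal W\defeq\mathcal X(BV)\times B(M\otimes\Q)$, and define
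$f_0,f_1\colon\mathcal X(E)\times BM\to\mathcal W$ as follows. The map $f_0$ is induced by
$\delta_0$ and the zero map $M\to M\otimes\Q$. The map $f_1$ is induced by $\delta_1$ and the
inclusion $M\subseteq M\otimes\Q$. If $F_0\le F_p$ then $V_{F_p}\subseteq V_{F_0}$, so by
Lemma~\ref{lem:conj} the formula
\[
L_{F_0}\times V_{F_p}\times(M\otimes\Q)\to G(k),\qquad(g,v,\mu)\mapsto\ev_1(g)\,a^{v+\mu}
\]
defines a homomorphism. These homomorphisms assemble to a map $\Psi\colon\mathcal W\to BG(k)$.

By construction $\Psi f_0=\ev_1\circ\,\pi$. On the groupoid $BL_{F_0}\times E(F_p)\times BM$, the
map $\Psi f_1$ is the functor
\[
(g,\,x\to y,\,\mu)\longmapsto\ev_1(g)\,a^{y-x+\mu}=a^y\ev_a(gt^\mu)\,a^{-x},
\]
where the equality follows from Lemma~\ref{lem:conj} and the centrality of $a^\mu$. Hence
$x\mapsto a^x$ is a natural isomorphism from $\ev_a\circ\,\pi$ to this functor. Its formula does
not involve the chain $F_0\le\dots\le F_p$, so the resulting homotopies are compatible with all
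faces and degeneracies. We conclude that $\Psi f_1$ is homotopic to $\ev_a\circ\,\pi$.

A $\Q$-vector space has trivial homology with coefficients in $\Z/m$. The projection
$q\colon\mathcal W\to\mathcal X(*)$ is thus an isomorphism on $\Z/m$-homology. Since
$qf_0=qf_1$, the maps $f_0$ and $f_1$ agree on $\Z/m$-homology. So do $\ev_1$ and $\ev_a$.

Finally, $q$ has a section. The kernel of $q_*$ on integral homology is therefore the homology
of the pair $(\mathcal W,\mathcal X(*))$, which is uniquely divisible by the previous paragraph.
It contains the image of $f_{1*}-f_{0*}$. Its image under $\Psi_*$ is a divisible subgroup
containing the image of $\ev_a-\ev_1$.
\end{proof}

\begin{corollary}
Let $k$ be algebraically closed. Let $S$ be a $k$-variety in which any two $k$-points are joined
by a chain of images of morphisms $\Gm\to S$, for example a torus of any dimension. Then the
specialization $\rmH_*(G(k[S]),\Z/m)\to\rmH_*(G(k),\Z/m)$ is the same at all points of $S(k)$.
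\end{corollary}

\begin{proof}
Pull back along each morphism in the chain and apply Theorem~\ref{thm:rig}.
\end{proof}

\begin{remark}
Neither hypothesis in the first assertion of Theorem~\ref{thm:rig} can be dropped. For $G=\Gm$,
the class of $t$ in $\rmH_1(R^\times)$ specializes to $a\in k^\times$ integrally, and to the
class of $a$ in $k^\times/k^{\times m}$ with coefficients in $\Z/m$.
\end{remark}

\section{Stability and Milnor $\mathrm K$-theory}\label{sec:stab}

The last result extends Suslin's stability theorem from $k$ to $k[t,t^{-1}]$.

\begin{theorem}\label{thm:stab}
Let $n\ge1$. Then $\rmH_d(\GL_n(R),\GL_{n-1}(R))=0$ for $d<n$, and
\[
\rmH_n(\GL_n(R),\GL_{n-1}(R))\cong\KM_n(k)\oplus\KM_{n-1}(k).
\]
In particular, the range is optimal whenever $\KM_{n-1}(k)\ne0$.
\end{theorem}

We filter $\calZ^n$ by the simplicial subgroupoids $F_j\calZ^n$ on which $\dim V_0\ge n-j$.
Separating $V_0$ from the other summands gives an equivalence
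\begin{equation}\label{eq:gr}
F_j\calZ^n/F_{j-1}\calZ^n\simeq B\GL_{n-j}(k)_+\wedge\mathcal D_j.
\end{equation}
Here the pointed simplicial space $\mathcal D_j$ consists in degree $p$ of a base point and the
groupoid of $j$-dimensional spaces with a decomposition $V_1\oplus\dots\oplus V_p$. The inner
faces add adjacent summands. The face $d_0$ gives the base point unless $V_1=0$, and $d_p$ gives
the base point unless $V_p=0$. Note that $\mathcal D_0\simeq S^0$.

\begin{lemma}\label{lem:bar}
We have $\widetilde\rmH_d(\mathcal D_j)=0$ for $d<j$. The group $\widetilde\rmH_j(\mathcal D_j)$
is $\Z$ for $j\le1$ and zero for $j\ge2$.
\end{lemma}

\begin{proof}
Let $j\ge1$. Let $\mathcal S_j$ be the nerve of the poset of all subspaces of $k^j$, modulo the
chains that do not run from $0$ to $k^j$. It is the double suspension of the Tits building. By
the Solomon--Tits theorem, its reduced homology is the Steinberg module $\St_j$, placed in
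degree $j$.

Send a decomposition of $k^j$ to the flag of its partial sums. In each simplicial degree this map
is bijective on $\GL_j(k)$-orbits, and on stabilizers it is the inclusion of a block diagonal
group into a block triangular group. Lemma~\ref{lem:center} applies to this inclusion, with a
cocharacter that is scalar on each block. Hence $\mathcal D_j$ has the homology of the pointed
homotopy orbits of $\mathcal S_j$, that is,
\[
\widetilde\rmH_d(\mathcal D_j)\cong\rmH_{d-j}(\GL_j(k),\St_j).
\]
We have $\St_1=\Z$. For $j\ge2$ the coinvariants of $\St_j$ vanish, as in \cite{LS}. Indeed,
$\St_j$ is generated by the apartment classes $[v_1,\dots,v_j]$ of ordered bases, and these all
have the same image $c$ in the coinvariants. The relation
\[
[v_1,v_2,\dots]=[v_1,v_1+v_2,\dots]+[v_1+v_2,v_2,\dots]
\]
gives $c=2c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stab}]
By Theorem~\ref{thm:fund}, the groups in question are the reduced homology groups of the cofiber
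of the map $\calZ^{n-1}\to\calZ^n$ that adds a line to $V_0$. This map preserves the filtrations.
By \eqref{eq:gr}, the cofiber has a finite filtration with quotients
\[
\mathcal C_{n-j}\wedge\mathcal D_j,\qquad0\le j\le n,
\]
where $\mathcal C_m$ is the cofiber of $B\GL_{m-1}(k)_+\to B\GL_m(k)_+$ and $\mathcal C_0=S^0$.
By Theorem~\ref{thm:suslin} and Lemma~\ref{lem:bar}, these quotients have no reduced homology
below degree $n$. This proves the first assertion.

In degree $n$ the quotients have homology $\KM_n(k)$ for $j=0$, $\KM_{n-1}(k)$ for $j=1$, and
zero for $j\ge2$. Put $H\defeq\rmH_n(\GL_n(R),\GL_{n-1}(R))$. We obtain an exact sequence and a
surjection
\[
\KM_n(k)\xrightarrow{\ \iota\ }H\to H'\to0,\qquad\rho\colon\KM_{n-1}(k)\to H'.
\]
The map $\iota$ is induced by $k\subseteq R$. To describe $\rho$, note that
$\widetilde\rmH_1(\mathcal D_1)=\rmH_1(\calZ^1,F_0\calZ^1)=R^\times/k^\times$ is generated by the
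class of $t$. The compatibility with \eqref{eq:sum} then shows that, up to a sign,
$\rho\{a_1,\dots,a_{n-1}\}$ is the class of the block sum product of
$a_1,\dots,a_{n-1},t\in\rmH_1(\GL_1(R))$.

Now apply Theorem~\ref{thm:suslin} to the field $k(t)$. This gives a homomorphism
$H\to\KM_n(k(t))$ that takes block sum products of units to symbols. Compose it with the residue
$\partial\colon\KM_n(k(t))\to\KM_{n-1}(k)$ at $t=0$. The composite kills the image of $\iota$, and
the induced map on $H'$ is left inverse to $\rho$ up to a sign. So $\rho$ is an isomorphism.
Composing instead with the specialization $\KM_n(k(t))\to\KM_n(k)$ attached to the uniformizer
$t$ gives a left inverse to $\iota$. Hence $H\cong\KM_n(k)\oplus\KM_{n-1}(k)$.
\end{proof}

\appendix
\section{Homological ingredients}\label{app}

We record here the three general results on group homology that were used above.

\begin{lemma}\label{lem:compare}
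Let $H\to H'$ be a homomorphism, and let $f\colon X\to X'$ be an equivariant map from an
$H$-space to an $H'$-space. Assume one of the following:
\begin{itemize}
\item $f$ is a map of simplicial sets; or
\item $f$ is a map of cell complexes that takes cells homeomorphically to cells, and all cell
stabilizers fix their cells pointwise.
\end{itemize}
If in each dimension $f$ is bijective on orbits and induces homology isomorphisms on stabilizers,
then $X_{\mathrm hH}\to X'_{\mathrm hH'}$ is a homology equivalence.
\end{lemma}

\begin{proof}
By Shapiro's lemma, $f$ induces an isomorphism on the first pages of the spectral sequences
$E^1_{p,q}=\rmH_q(H,C_p(X))\Rightarrow\rmH_{p+q}(X_{\mathrm hH})$.
\end{proof}

\begin{lemma}[cf.\ \cite{NS}]\label{lem:center}
Let $L\ltimes U$ be a semidirect product, and let $\lambda\colon k^\times\to L$ be a homomorphism
with central image. Suppose that $U$ has a finite central series, stable under
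$\lambda(k^\times)$, such that each quotient is a $k$-vector space on which $\lambda(a)$ acts as
$a^w$ for some integer $w>0$. Then $BL\to B(L\ltimes U)$ is a homology equivalence.
\end{lemma}

\begin{proof}
It suffices to show that $\rmH_*(L,\rmH_q(U,\F))=0$ for every prime field $\F$ and every $q>0$.
If $\operatorname{char}\F\ne\operatorname{char}k$, then $k$-vector spaces are $\F$-acyclic, and so
is $U$. We may thus assume that $\F\subseteq k$.

Let $V$ be an $\F$-vector space. Then $\rmH_*(V,\F)$ is the exterior algebra on $V$, the divided
power algebra on $V$, or their tensor product, according as the characteristic is $0$, $2$ or
odd. We apply the Hochschild--Serre spectral sequence along the central series. It shows that,
for $q>0$, the $k^\times$-module $\rmH_q(U,\F)$ has a finite filtration whose quotients are
subquotients of modules
\[
N=V_1\otimes_\F\dots\otimes_\F V_r,\qquad r\ge1,
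\]
where $V_i$ is a $k$-vector space of weight $w_i>0$. Put $w\defeq\sum_i w_i$.

We claim that each such $N$ is annihilated by an element of $\F[k^\times]$ of augmentation $1$.
In characteristic zero we take $([2]-2^w)/(1-2^w)$. In characteristic $p$, choose a finite
$\F_p$-subspace $W\subseteq k$ of dimension greater than $w$, which is possible since $k$ is
infinite. For fixed $v_i\in V_i$, the function
\[
a\longmapsto a^{w_1}v_1\otimes\dots\otimes a^{w_r}v_r
\]
on $W$ is a homogeneous polynomial of degree $w$ in the coordinates of $a$. Each of its monomials
omits some coordinate, so its sum over $W$ is zero. It also vanishes at $0$. Hence
$-\sum_{a\in W\setminus0}[a]$ annihilates $N$, and this element has augmentation $1$.

A product of such elements annihilates $\rmH_q(U,\F)$. On the other hand, a central element of
$L$ acts as the identity on the homology of $L$ with any coefficients. The product therefore acts
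on $\rmH_*(L,\rmH_q(U,\F))$ both as zero and as the identity.
\end{proof}

\begin{theorem}[Suslin \cite{Sus84}; see also \cite{NS}]\label{thm:suslin}
Let $K$ be an infinite field and $m\ge1$. Then $\rmH_d(\GL_m(K),\GL_{m-1}(K))=0$ for $d<m$. There
is an isomorphism
\[
\rmH_m(\GL_m(K),\GL_{m-1}(K))\cong\KM_m(K)
\]
that takes the block sum product of $a_1,\dots,a_m\in\rmH_1(\GL_1(K))$ to the symbol
$\{a_1,\dots,a_m\}$.
\end{theorem}

\end{document}
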